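\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
\large First Betti number, collapse, and Hausdorff dimension
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We find the optimal bound for the drop of the first Betti number under a lower Ricci curvature bound, in terms of the rectifiable and Hausdorff dimensions of the limit. It follows that these two dimensions agree for limits of $n$-manifolds when $n\le 9$, while they can differ for every $n\geq 10$.
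\end{abstract}

\section{Introduction}

Write $\mathfrak{M}_{Ric}(n,c,D)$ for the family of closed Riemannian $n$-manifolds with $Ric\geq c$ and diameter at most $D$. A Gromov--Hausdorff limit $X$ of a sequence $X_i$ in this family has two natural dimensions. The \textit{rectifiable dimension} is the largest $k$ for which $X$ has a $k$-regular point. The Hausdorff dimension $s$ is at least $k$, and Pan and Wei \cite{PW} discovered that it can be larger. Zamora \cite{Z} proved that if $\beta_1(X_i)\geq r$ for all $i$, then
\begin{equation}\label{old}
\beta_1(X)\geq r+k-n .
\end{equation}
Our main result gives the exact term by which (\ref{old}) improves when $s>k$.

\begin{thm}\label{main}
Suppose $X_i\in\mathfrak{M}_{Ric}(n,c,D)$ satisfy $\beta_1(X_i)\geq r$ and converge to a space $X$ of rectifiable dimension $k$ and Hausdorff dimension $s$. Then (\ref{old}) holds, and if $s>k$, then $k\geq 2$ and
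\[ \beta_1(X)\geq r+k-n+\frac{4s(s-k+1)}{k-1}. \]
In particular, one always has $\beta_1(X)\geq r+s-n$.
\end{thm}

For $s=k$, collapsing flat tori give equality in (\ref{old}). For $s>k$, Theorem \ref{main} is the only restriction relating $n$, $k$, $s$, and the drop of $\beta_1$.

\begin{thm}\label{sharp}
Let $n$, $k\geq 2$, $b\geq 0$ be integers and $s>k$ a real number with
\[ b\leq n-k-\frac{4s(s-k+1)}{k-1}. \]
Then for some $c$ and $D$, there is a sequence $X_i\in \mathfrak{M}_{Ric}(n,c,D)$ whose limit $X$ has rectifiable dimension $k$, Hausdorff dimension $s$, and $\beta_1(X)=\beta_1(X_i)-b$.
\end{thm}

The result has content even when $\beta_1$ does not drop.

\begin{cor}\label{nine}
An $\RCD(K,N)$ space, compact or not, of rectifiable dimension $k\geq 1$ has Hausdorff dimension at most
\[ \max\Big\{k,\ \tfrac12\Big(k-1+\sqrt{(k-1)(N-1)}\Big)\Big\}. \]
If $N\leq 9$, its Hausdorff dimension equals $k$. For each $n\geq 10$, this equality fails for some limit of a sequence in some $\mathfrak{M}_{Ric}(n,c,D)$.
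\end{cor}

\begin{rem}\label{general}
We prove Theorem \ref{main} in greater generality. The $X_i$ may be $\RCD(K,N)$ spaces of diameter $\leq D$, with $N$ in place of $n$. Also, $s$ may be the Assouad dimension of $X$: the infimum of those $\sigma$ for which there is $C$ such that, for all $\rho\leq R$, every $R$-ball is covered by $C(R/\rho)^\sigma$ balls of radius $\rho$.
\end{rem}

Inequality (\ref{old}) was extended to $\RCD$ spaces by Santos-Rodr\'iguez and Zamora \cite{SZ}, with $n$ the rectifiable dimension of the $X_i$, and was reproved by Huang, Huang, Wang, and Zhu \cite{HHWZ}. These results involve only the rectifiable dimension of $X$. For the Hausdorff dimension of a collapsed limit, the best general bound we know of is $s\leq n-1$, due to Cheeger and Colding \cite{CC} (see \cite{DG} for $\RCD$ spaces). The examples in Theorem \ref{sharp} are those of Pan and Wei with a torus in place of a circle; compact examples of this kind appear in \cite{DHPW}. What is new is that these examples are extremal.

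The idea of the proof is as follows. If $\beta_1$ drops by $b$, then $X$ is locally the quotient of an $\RCD$ space by a free action of $\R^a$ with $a\geq b$. Along a geodesic of $X$, the density of the measure is a product of three factors: a Riemannian Jacobian, the volume of the orbits, and a weight. The Hausdorff dimension can exceed $k$ only if the Jacobian blows up near the cut locus, and Bochner's inequality then forces another factor to decay. The orbits cannot shrink, so only the weight can decay, and it has at most $n-k-b$ dimensions at its disposal. The best constant in Hardy's inequality then gives the sharp bound.

\section{Preliminaries}

This section collects the results we quote, and two lemmas on abelian group actions.

\subsection{$\RCD$ spaces}

Fix a real number $N\geq 1$. We use freely that $\RCD(K,N)$ spaces $(X,d,\mu)$ include the complete manifolds with $Ric\geq K$ and dimension $\leq N$, that the class is closed under coverings, and that it is compact for pointed measured Gromov--Hausdorff convergence once the measures are normalized. We also use the Bishop--Gromov and measure contraction inequalities, and the fact that geodesics do not branch \cite{Deng}. A point is \textit{$k$-regular} if all its blow-ups are $\R^k$. We write $\dim X$ for the rectifiable dimension, $P_t$ for the heat flow, and $p_t^y=p_t(y,\cdot)$ for the heat kernel.

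\begin{thm}\label{structure}
(Bru\`e--Semola \cite{BS}, Ambrosio--Honda--Tewodrose \cite{AHT}, Kitabeppu \cite{Kit}, Kitabeppu--Lakzian \cite{KL}) Let $X$ be $\RCD(K,N)$ and $k=\dim X$. Then $k\leq N$, and there is a set $\mathcal{R}$ of full measure, consisting of $k$-regular points, on which
\[ \theta_X(x):=\lim_{r\to0}\frac{\mu(B_r(x))}{\omega_kr^k}=\lim_{t\to 0}\frac{1}{(4\pi t)^{k/2}p_t(x,x)}\in(0,\infty). \]
Moreover, $\mu=\theta_X\,\mathcal{H}^k|_{\mathcal{R}}$. The rectifiable dimension is lower semicontinuous under convergence. If $k\leq 1$, then $X$ is isometric to a point, a circle, or a closed interval of $\R$, possibly unbounded.
\end{thm}

\begin{thm}\label{rays}
(Cavalletti--Mondino \cite{CM}) Let $X$ be $\RCD(0,N)$ with $N>1$, let $S\subset X$ be closed and non-empty, and put $d_S=d(\cdot,S)$. Up to a null set, $X\setminus S$ is partitioned into \textit{rays}, that is, maximal geodesics $\gamma:(0,\ell)\to X$ with $d_S(\gamma(t))=t$. There is a disintegration
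\[ \mu|_{X\setminus S}=\int \gamma_*(h\,dt)\,dq(\gamma), \]
where $h=h_\gamma>0$ and $h^{1/(N-1)}$ is concave. On $X\setminus S$, the Laplacian $\Delta d_S$ is a Radon measure bounded above by $(N-1)\mu/d_S$, and its absolutely continuous part has density $(\log h)'$. For locally Lipschitz $g$, one has $(g\circ\gamma)'=\la\nabla g,\nabla d_S\ra\circ\gamma$ almost everywhere.
\end{thm}

The concavity implies
\begin{equation}\label{concave}
-\frac{N-1}{\ell-t}\leq(\log h)'(t)\leq\frac{N-1}{t},\qquad h(u)\geq (u/t)^{N-1}h(t)\quad\text{for }u\leq t.
\end{equation}

\subsection{Calculus}

In this subsection $X$ is $\RCD(0,N)$. The Gaussian bounds of \cite{JLZ}, together with the time derivative bound of \cite{Dav}, give $C=C(N)$ with
\begin{equation}\label{gauss}
\Big(1+\frac{d(y,\cdot)}{\sqrt t}\Big)\big(p^y_t+\sqrt t\,|\nabla p^y_t|+t|\Delta p^y_t|\big)\leq Cp^y_{2t},\qquad p^y_\tau\leq Cp_{2t}(y,y)\ \text{ for } \tau\in[t,4t].
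\end{equation}
We use the second order calculus of \cite{Gig}. The tangent module has dimension $\dim X$, and each $f\in D(\Delta)$ has a Hessian with $\|\nabla^2f\|_2\leq\|\Delta f\|_2$. Test functions are the bounded Lipschitz $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$. Good cut-off functions, which are Lipschitz with bounded Laplacian, are provided by \cite{MN}.

\begin{thm}\label{han}
(Han \cite{Han}) Every test function $f$ satisfies, in the sense of measures,
\[ \tfrac12\Delta|\nabla f|^2-\la\nabla f,\nabla\Delta f\ra\geq Q(f):=|\nabla^2f|^2+\frac{(\Delta f-\tr\nabla^2f)^2}{N-\dim X}. \]
If $N=\dim X$, then $\Delta f=\tr\nabla^2 f$ and the last term is omitted.
\end{thm}

The map $Q:D(\Delta)\to L^1$ is continuous. Differentiating $P_{\tau-\sigma}|\nabla P_\sigma f|^2$ in $\sigma$ as usual, we get for bounded Lipschitz $f\in D(\Delta)$ that
\begin{equation}\label{BE}
|\nabla P_\tau f|^2\leq P_\tau|\nabla f|^2-2\int_0^\tau P_{\tau-\sigma}\big(Q(P_\sigma f)\big)\,d\sigma .
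\end{equation}

\begin{thm}\label{split}
(Cheeger--Colding, Bru\`e--Pasqualetto--Semola \cite{BPS}) For each $\delta>0$, if $(\rho^{-1}X,z)$ is close enough to $\R^k$ in the pointed measured sense, then there is a $C(N)$-Lipschitz harmonic map $\Phi:B_{4\rho}(z)\to\R^k$ for which each $|\la\nabla\Phi^\alpha,\nabla\Phi^\beta\ra-\delta_{\alpha\beta}|$ has average at most $\delta$.
\end{thm}

\begin{thm}\label{serre}
(Serre \cite{Serre}) If $k\geq 2$ and $M$ is a smooth compactly supported field of positive semidefinite symmetric $k\times k$ matrices on $\R^k$, then
\[ \int(\det M)^{1/(k-1)}\leq C(k)\,\|\operatorname{div}M\|_1^{k/(k-1)}. \]
\end{thm}

\subsection{Equivariant convergence and quotients}

All groups act by measure preserving isometries. By \cite{FY}, when pointed spaces converge, closed groups acting on them subconverge equivariantly to a closed group, and the quotients converge to the quotient.

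\begin{thm}\label{gkms}
(Galaz-Garc\'ia--Kell--Mondino--Sosa \cite{GKMS}) If a compact group $G$ acts on an $\RCD(K,N)$ space $Z$, then $Z/G$ with the push-forward measure is $\RCD(K,N)$. Pulling back identifies $W^{1,2}(Z/G)$ with the invariant elements of $W^{1,2}(Z)$, and preserves $|\nabla f|$. The quotient by a free proper action of a discrete group, with the locally induced measure, is also $\RCD(K,N)$.
\end{thm}

\begin{defn}
For an integer $b\geq0$, let $\Q_b(K)$ be the class of quotients $X=Y/\R^a$, where $Y$ is $\RCD(K,N)$, $a\geq b$, and $\R^a$ acts properly (hence freely).
\end{defn}

For such an $X$ we put $Z=Y/\mathbb{Z}^a$. The torus $T^a$ acts freely on $Z$ with quotient $X$, so both $Z$ and $X$ are $\RCD(K,N)$. We identify functions on $X$, such as $\theta_X$, with invariant functions on $Z$, such as $\theta_Z$. This identification commutes with $\Delta$ and $P_t$.

The next lemma is close to the rank stability theorem of \cite{HHWZ}. For a group $G$ acting on $(Y,y)$, write $G(\rho)=\{g\in G: d(gy,y)\leq\rho\}$.

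\begin{lem}\label{limit}
Let $(Y_i,y_i)$ be $\RCD(K_i,N)$ spaces with $K_i\to K$, and let $G_i$ be closed abelian groups acting on them. Let $\psi_i:G_i\to\R^b$ be continuous homomorphisms such that, for each $\rho>0$, the set $\psi_i(G_i(\rho))$ spans $\R^b$ for large $i$. If the pointed spaces $Y_i/G_i$ converge to $X$, then there is a submetry $X'\to X$ with $X'\in\Q_b(K)$ that restricts to an isometry between two balls.
\end{lem}

\begin{proof}
Pass to an equivariant limit $(Y,y,G)$, so that $X=Y/G$. Being locally compact abelian, $G$ has the form $\R^a\times G_1$, where $G_1$ has a compact open subgroup $L$ \cite[Theorem 24.30]{HR}. The stabilizer $G(0)$ is compact, so it lies in $G_1$, and after enlarging $L$ we may assume it lies in $L$. Since $H=\R^a\times L$ is open and the sets $G(\rho)$ are compact, there is $\rho>0$ with $G(2\rho)\subset H$. Hence the submetry from $X':=Y/H$ to $X$ is an isometry on the ball of radius $\rho/2$ around $[y]$. As $X'=(Y/L)/\R^a$, it remains to show that $a\geq b$.

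There is $C$ such that for every $l\geq1$, the set $G(2\rho)^l$ lies in $[-Cl,Cl]^a\times L$. So, for another constant $C$, the set $G(2\rho)^ly$ is covered by $Cl^a$ balls of radius $\rho/4$. Fix $l$. For large $i$, the set $G_i(\rho)^ly_i$ is covered by $Cl^a$ balls of radius $\rho/2$, and therefore $G_i(\rho)^l$ is covered by $Cl^a$ translates of $G_i(\rho)$.

Among the bases of $\R^b$ contained in the compact set $\psi_i(G_i(\rho))$, choose one with the largest $|\det|$. In this basis, $\psi_i(G_i(\rho))\subset[-1,1]^b$ by Cramer's rule, while $\psi_i(G_i(\rho)^l)$ contains $\{0,\dots,\lfloor l/b\rfloor\}^b$. Thus $(l/b)^b\leq 3^bCl^a$ for every $l$, and $a\geq b$.
\end{proof}

If $X$ is $\RCD$, then $\dim X'=\dim X$, since regular points of the top dimension are dense. Any covering bound for balls of $X'$ passes to balls of $X$. The lemma applies in particular to sequences in $\Q_b(K_i)$, with $\psi_i$ a linear projection.

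The blow-up in the next proof is similar to one used in \cite{NPZ}.

\begin{lem}\label{orbits}
Let $X=Z/T^a\in\Q_b(K)$ and $k=\dim X$. Then $\dim Z=k+a$, so $k+b\leq N$. On each bounded set, the function $W:=\theta_X/\theta_Z$ is almost everywhere bounded below by a positive constant.
\end{lem}

\begin{proof}
Take $y\in\mathcal{R}(Z)$ projecting to $x\in\mathcal{R}(X)$. For $v\in T^a$, put $|v|=d(vy,y)$, and let $\|v\|$ be the flat distance from $v$ to $0$. If $n(r)$ is the largest size of a $2r$-separated subset of the orbit of $y$, then
\begin{equation}\label{tube}
n(r)\,\mu_Z(B_r(y))\leq\mu_X(B_r(x))\leq n(r)\,\mu_Z(B_{3r}(y)).
\end{equation}
By freeness and compactness, $|v|\geq c$ whenever $\|v\|\geq1/4$, with $c>0$ uniform for $y$ in a bounded set. Since $|lv|\leq l|v|$ for $l\in\mathbb N$, we get $|v|\geq c'\|v\|$ for all $v$. Hence $n(r)\geq c''r^{-a}$, with the same uniformity.

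Now let $0\neq v_i\to0$, and rescale $Z$ by $1/|v_i|$. A subsequence converges to $\R^{\dim Z}$ with an abelian group $G$ whose quotient is $\R^k$, and $v_i\to g\in G$. By \cite[Corollary 16]{Z}, the orbit of the origin is a linear subspace. On it, $g$ commutes with a transitive group, so it has constant displacement and is a translation. This shows that $|2v|/|v|\to2$ as $v\to 0$. Iterating, $|v|\leq C_\eta\|v\|^{1-\eta}$ for each $\eta\in(0,1)$, so $n(r)\leq C_\eta r^{-a/(1-\eta)}$. By (\ref{tube}), $\dim Z=k+a$. The first inequality in (\ref{tube}) then gives the bound on $W$.
\end{proof}

\subsection{Homology and Ricci curvature bounds}

$\RCD(K,N)$ spaces are semi-locally simply connected \cite{Wang}. The following is therefore contained in \cite[Theorem 19 and Corollary 20]{Z}, once loops in small balls are subdivided into short loops.

\begin{thm}\label{SW}
(Sormani--Wei \cite{SW}, Wang) If compact $\RCD(K,N)$ spaces $X_i$ converge to a compact space $X$, then there are $\rho_i\to0$ and, for large $i$, surjections $H_1(X_i)\to H_1(X)$ whose kernels are generated by loops of length at most $\rho_i$.
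\end{thm}

\section{Proof of the main results}

\subsection{The density along rays}

On a smooth weighted manifold, $\Delta f=\tr\nabla^2f+\la\nabla f,\nabla\log\theta_X\ra$. We first prove a version of this formula for all $\RCD(0,N)$ spaces. Brena, Gigli, Honda, and Zhu \cite{BGHZ} used the heat kernel to obtain a related integration by parts formula where $\mu(B_r)/r^k$ is bounded below, an assumption we cannot make. Our interpolation is modelled on the commutator estimate of Ambrosio and Trevisan \cite{AT}.

\begin{lem}\label{heat}
Let $X$ be $\RCD(0,N)$ and put $H_t(y)=p_{2t}(y,y)$. If $f\in D(\Delta)$ is Lipschitz with compact support, then as $t\to0$,
\[ \la\nabla f,\nabla\log H_t\ra\to\tr\nabla^2f-\Delta f\quad\text{in }L^2_{loc}. \]
\end{lem}

\begin{proof}
Write $p_\tau$ for $p_\tau^y$. For a symmetric tensor $T$ and a function $g$, define
\begin{align*}
A_tT(y)&=\frac{4}{H_t(y)}\int_0^t\!\!\int T(\nabla p_\tau,\nabla p_{2t-\tau})\,d\mu\,d\tau,\\
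B_tg(y)&=\frac1{H_t(y)}\int g\Big(p_t^2+2\int_0^t\big(\la\nabla p_\tau,\nabla p_{2t-\tau}\ra+p_\tau\Delta p_{2t-\tau}\big)d\tau\Big)d\mu .
\end{align*}
By (\ref{gauss}), both kernels are bounded by $C$ times the kernel of $P_{2t}+\int_0^t(\tau t)^{-1/2}P_{2\tau}\,d\tau$. After multiplication by the distance, they are bounded by $C\sqrt t$ times that kernel. So $A_t$ and $B_t$ are uniformly bounded on $L^2$, and their commutators with a bounded Lipschitz function have norm $O(\sqrt t)$ on $L^2$ and on $L^\infty$. Integration by parts gives $B_t1=1$. Hence $B_tg\to g$ in $L^2_{loc}$, first for compactly supported Lipschitz $g$, and then for all $g\in L^2$.

We claim that
\begin{equation}\label{duhamel}
\la\nabla f,\nabla\log H_t\ra=A_t\nabla^2f-B_t\Delta f .
\end{equation}
Let $I_\tau(y)=\int p_\tau\la\nabla f,\nabla p_{2t-\tau}\ra\,d\mu$. Using the heat equation and one integration by parts, and then the definition of the Hessian,
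\begin{align*}
\partial_\tau I_\tau&=\int\big(\Delta p_\tau\la\nabla f,\nabla p_{2t-\tau}\ra+\Delta p_{2t-\tau}\la\nabla f,\nabla p_\tau\ra+p_\tau\Delta p_{2t-\tau}\Delta f\big)d\mu\\
&=\int\big(-2\nabla^2f(\nabla p_\tau,\nabla p_{2t-\tau})+\Delta f\,(\la\nabla p_\tau,\nabla p_{2t-\tau}\ra+p_\tau\Delta p_{2t-\tau})\big)d\mu .
\end{align*}
At one end, $I_t=-\frac12\int p_t^2\Delta f\,d\mu$. For the other end, the semigroup property gives
\[ I_\tau=\int p_t^w\,P_\tau\la\nabla f,\nabla p^w_{t-\tau}\ra\,d\mu(w). \]
As $\tau\to0$, this converges in $L^2_{loc}$ to $\int p_t^w\la\nabla f,\nabla p_t^w\ra d\mu(w)$, by dominated convergence and (\ref{gauss}). The limit is $\frac12\la\nabla f,\nabla H_t\ra$, because $H_t=\int(p^w_t)^2d\mu(w)$. Integrating in $\tau$ proves (\ref{duhamel}).

It remains to show that $A_tT\to\tr T$ for every symmetric $T\in L^2$. Let $u$ be a compactly supported test function. Subtracting $u$ times (\ref{duhamel}) for $u$ from (\ref{duhamel}) for $u^2/2$, we get
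\[ A_t(du\otimes du)=B_t|\nabla u|^2+[u,A_t]\nabla^2u-[u,B_t]\Delta u\ \longrightarrow\ |\nabla u|^2 . \]
By the commutator bound, $A_t(g\,du\otimes du)\to g|\nabla u|^2$ for bounded Lipschitz $g$. Such tensors span a dense subspace of the symmetric $L^2$ tensors, and the lemma follows.
\end{proof}

To apply this to a distance function we regularize it by an obstacle problem, following an idea of Gigli and Mosconi \cite{GM}. Below, $h$ is the density on the rays of $d_p=d(p,\cdot)$.

\begin{lem}\label{obstacle}
Let $X$ be $\RCD(0,N)$ with $N>1$. Let $p\in X$ and $0<4\delta<R$, with $S=\{d_p\geq R\}$ non-empty, and put
\[ U=\{d_p+d_S=R\}\cap\{2\delta\leq d_p\leq R-2\delta\}. \]
There is a compactly supported Lipschitz $F\in D(\Delta)$ such that $|\nabla F|\leq1$ near $U$, $F=d_p$ on $U$, and $\Delta F=(\log h)'$ almost everywhere on $U$.
\end{lem}

\begin{proof}
Take a smooth $\chi:[0,\infty)\to\R$, constant near $0$ and near $\infty$, with $0\leq\chi'\leq1$ and $\chi(t)=t$ on $[\delta,R]$. The bounded 1-Lipschitz functions $\psi^+=\chi(d_p)$ and $\psi^-=R-\chi(d_S)$ satisfy $\psi^-\leq\psi^+$. By Laplacian comparison, there is $C$ with $P_\tau\psi^+\leq\psi^++C\tau$ and $P_\tau\psi^-\geq\psi^--C\tau$ for all $\tau>0$.

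Fix $\tau$, and iterate $f\mapsto\min\{\psi^+,P_\tau f+C\tau\}$ starting from $\psi^+$. The iterates decrease, stay above $\psi^-$, and are 1-Lipschitz. Their limit satisfies $f_\tau=\min\{\psi^+,P_\tau f_\tau+C\tau\}$. Where $f_\tau<\psi^+$, we have $P_\tau f_\tau-f_\tau=-C\tau$. Where $f_\tau=\psi^+$, we have $-C\tau\leq P_\tau f_\tau-f_\tau\leq P_\tau\psi^+-\psi^+\leq C\tau$. So a locally uniform sublimit $f$ as $\tau\to0$ is 1-Lipschitz, lies between $\psi^-$ and $\psi^+$, and has $|\Delta f|\leq C$. Let $F$ be $f$ times a good cut-off function equal to $1$ near $U$. Near $U$ we have $R-d_S\leq F\leq d_p$, with equalities on $U$.

If $w\geq0$ is Lipschitz and $\Delta w$ is a Radon measure, then $\Delta w\geq0$ on $\{w=0\}$. Indeed, for compactly supported Lipschitz $\zeta\geq0$,
\[ \int\zeta(1-w/\varepsilon)^+\,d\Delta w\geq-\int(1-w/\varepsilon)^+\la\nabla\zeta,\nabla w\ra\,d\mu\to0\quad\text{as }\varepsilon\to0 . \]
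Applying this near $U$ to $d_p-F$ and to $F-R+d_S$, we find that $\Delta F$ lies between the absolutely continuous parts of $-\Delta d_S$ and $\Delta d_p$ on $U$. Since geodesics do not branch, $d_p$ and $d_S$ partition $U$ into the same segments, with opposite orientations. By uniqueness of disintegration, the two densities are proportional on almost every segment. So by Theorem \ref{rays}, both bounds equal $(\log h)'$.
\end{proof}

The use of the heat flow in the next proof follows Mondino and Semola \cite{MS}.

\begin{prop}\label{riccati}
Let $X=Z/T^a\in\Q_b(0)$ have dimension $k\geq2$, put $m=N-k-a$, and let $p\in X$. Along almost every ray of $d_p$, the functions $\log\theta_X$ and $\log\theta_Z$ agree almost everywhere with locally absolutely continuous functions, and $J:=h/\theta_X$ satisfies
\begin{equation}\label{ric}
-(\log h)''\geq\frac{((\log J)')^2}{k-1}+\frac{((\log\theta_Z)')^2}{m}
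\end{equation}
in the sense of distributions. If $m=0$, then $(\log\theta_Z)'=0$ and the last term is omitted.
\end{prop}

\begin{proof}
The set $U$ of Lemma \ref{obstacle} consists of the segments $\gamma([2\delta,R-2\delta])$ of the rays with $\ell\geq R$. Letting $R$ and $\delta$ range over the rationals, it is enough to work on one such $U$. Note that $\nabla F=\nabla d_p$ almost everywhere on $U$, and that convergence in $L^1(U)$ implies, along a subsequence, convergence in $L^1$ on almost every segment.

The locally Lipschitz functions $\log H_t+\frac k2\log(8\pi t)$ converge almost everywhere to $-\log\theta_X$. By Lemma \ref{heat}, their derivatives along the rays converge in $L^2(U)$ to $\tr\nabla_X^2F-\Delta F$. The same argument applies to the heat kernel of $Z$, whose diagonal is an invariant function. This gives the absolute continuity, together with
\begin{equation}\label{traces}
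(\log J)'=\tr\nabla_X^2F,\qquad(\log\theta_Z)'=\Delta F-\tr\nabla^2_ZF .
\end{equation}

Next apply (\ref{BE}) to $F$ on $Z$, where $N-\dim Z=m$ by Lemma \ref{orbits}. Since $|\nabla F|\leq1$ near $U$, the Gaussian bounds give $P_\tau|\nabla F|^2\leq1+o(\tau)$ uniformly on $U$. Along the rays in $U$,
\[ \Big(\frac{P_\tau F-F}{\tau}\Big)'=\frac{\la\nabla P_\tau F,\nabla F\ra-1}{\tau}\leq\frac{|\nabla P_\tau F|^2-1}{2\tau}\leq o(1)-\frac1\tau\int_0^\tau P_{\tau-\sigma}\big(Q(P_\sigma F)\big)d\sigma . \]
As $\tau\to0$, the quotient on the left tends to $\Delta F$ in $L^2$, and the average on the right tends to $Q(F)$ in $L^1$. Hence $-(\log h)''=-(\Delta F)'\geq Q(F)$ on almost every segment.

For test functions, $2\nabla^2f(\nabla u,\nabla w)$ equals
\[ \la\nabla u,\nabla\la\nabla f,\nabla w\ra\ra+\la\nabla w,\nabla\la\nabla f,\nabla u\ra\ra-\la\nabla f,\nabla\la\nabla u,\nabla w\ra\ra . \]
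By approximation, $\nabla^2_XF$ is thus the restriction of $\nabla_Z^2F$ to the span of the gradients of invariant functions. Also, $\nabla^2_XF(\nabla F,\cdot)=\frac12d|\nabla F|^2=0$ almost everywhere on $U$. Therefore
\[ |\nabla_Z^2F|^2\geq|\nabla_X^2F|^2\geq(\tr\nabla_X^2F)^2/(k-1) \]
there, and (\ref{ric}) follows from (\ref{traces}).
\end{proof}

\subsection{Counting balls}

Fix $b$. For $2\leq k\leq N-b$, put $j=k-1$, and define $\lambda\geq0$ and $s_k$ by
\begin{equation}\label{lambda}
4j\lambda(1+\lambda)=N-b-k,\qquad s_k=\max\{k,\,j(1+\lambda)\}.
\end{equation}
Put $s_0=0$ and $s_1=1$. Since $j(1+\lambda)=\frac12\big(j+\sqrt{j(N-b-1)}\big)$, the sequence $s_k$ is increasing.

Proposition \ref{riccati} controls the measure $\mathcal{H}^k$, so it can only count balls that carry a definite amount of it.

\begin{defn}
Let $\dim X=k$ and $v>0$. A ball $B=B_r(x)$ is \textit{$v$-thick} if it contains a Borel set $A\subset\mathcal{R}$ with $\mu(A)\geq v\mu(B)$ on which $\theta_X\leq\mu(B)/(vr^k)$.
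\end{defn}

This notion is invariant under rescaling the distance or the measure.

\begin{prop}\label{count}
Let $X\in\Q_b(0)$ have dimension $k\geq2$, and let $x_0\in X$ and $v>0$. There is $C=C(X,x_0,v)$ such that for $r\leq1$, any family of disjoint $v$-thick balls of radius $r$ in $B_4(x_0)$ has at most $C(1+|\log r|)r^{-s_k}$ members.
\end{prop}

\begin{proof}
Let $\delta\in(0,1)$ be small, to be chosen independently of $r$. By Bishop--Gromov, we may assume $r\leq\delta/4$. For almost every pair $p,y\in B_4(x_0)$, we can write $y=\gamma(t)$ for a ray $\gamma:(0,\ell)\to X$ of $d_p$. Put $z=\gamma(t/2)$. Call $(p,y)$ \textit{good} if
\[ \text{(a) } t\geq\delta,\qquad\text{(b) }\theta_X(z)\geq\delta\text{ and }W(z)\leq1/\delta,\qquad\text{(c) }\ell-t\geq\delta r . \]

\textit{Step 1: half of the pairs are good.} Let $B_r(x)$ be a ball of the family, with its set $A$. Choose $p\in B_4(x_0)$ and $y\in A$ independently, according to the normalized restrictions of $\mu$. The probability that (a) fails tends to $0$ with $\delta$, uniformly in $y$, because $\mu$ has no atoms. By measure contraction towards $y$, the probability that (b) fails is at most
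\[ 2^N\mu\big(B_8(x_0)\cap(\{\theta_X<\delta\}\cup\{W>1/\delta\})\big)\big/\mu(B_4(x_0)), \]
which also tends to $0$. Now fix $p$, and let $E$ be the set of $y\in B_r(x)$ for which (a) holds and (c) fails. A ray meeting $E$ has $\ell\geq4r$, and its final segment of length $2r$ lies in $B_{3r}(x)$. By (\ref{concave}),
\[ \int_{\ell-\delta r}^\ell h\leq2^{N-1}\delta\int_{\ell-2r}^{\ell-r}h . \]
Hence $\mu(E)\leq2^{N-1}\delta\mu(B_{3r}(x))\leq6^N\delta\mu(A)/v$. So we can fix $\delta=\delta(X,x_0,v)$ such that $(p,y)$ is good with probability at least $1/2$.

Let $\mathcal{G}_p$ be the set of $y$ for which $(p,y)$ is good. By thickness, the average over $p$ of $\int_{A\cap\mathcal{G}_p}\theta_X^{-1}d\mu$ is at least $v^2r^k/2$. If the family has $M$ members, we conclude that
\begin{equation}\label{lower}
\frac{Mv^2r^k}{2}\leq\frac1{\mu(B_4(x_0))}\int_{B_4(x_0)}\int_{\mathcal{G}_p}\theta_X^{-1}\,d\mu\,d\mu(p).
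\end{equation}

\textit{Step 2: the Jacobian at a good point.} Fix $p$ and a ray to which Proposition \ref{riccati} applies. Put
\[ \ell_*=\min\{\ell,10\},\qquad e(u)=\ell_*-u,\qquad\alpha=(\log J)',\qquad\beta=(\log\theta_Z)', \]
so that $(\log h)'=\alpha+\beta+(\log W)'$. Consider $t$ with $y=\gamma(t)\in\mathcal{G}_p$. Discarding a null set of $t$, we may assume that at $t$ and $t/2$ the function $h$ is differentiable, $\theta_X$ and $\theta_Z$ agree with their continuous versions, and the bound of Lemma \ref{orbits} holds. Multiply (\ref{ric}) by $e$ and integrate over $[t/2,t]$:
\[ -\big[e(\log h)'\big]_{t/2}^t-\int_{t/2}^t(\alpha+\beta)-\log\frac{W(y)}{W(z)}\geq\int_{t/2}^te\Big(\frac{\alpha^2}{j}+\frac{\beta^2}{m}\Big). \]
Now use
\[ \frac{e\alpha^2}{j}\geq2\lambda\alpha-\frac{j\lambda^2}{e},\qquad\frac{e\beta^2}{m}\geq-\beta-\frac{m}{4e}, \]
the second being trivial if $m=0$. The terms with $\beta$ cancel, leaving
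\[ (1+2\lambda)\log\frac{J(t)}{J(t/2)}\leq\Big(j\lambda^2+\frac m4\Big)\log\frac{e(t/2)}{e(t)}+\log\frac{W(z)}{W(y)}-\big[e(\log h)'\big]_{t/2}^t . \]
The last term is bounded above by (\ref{concave}) and (a). The term before it is bounded above by (b) and Lemma \ref{orbits}. Since $m\leq N-b-k$, (\ref{lambda}) gives $j\lambda^2+m/4\leq j\lambda(1+2\lambda)$. Hence $J(t)\leq Ce(t)^{-j\lambda}J(t/2)$. By (a), (b), and (\ref{concave}), $J(t/2)\leq h(t/2)/\delta\leq C\int_0^{\ell_*}h$. So
\[ J(t)\leq C\,e(t)^{-j\lambda}\int_0^{\ell_*}h . \]

\textit{Step 3: integration.} By (c) and $t\leq 8$, we have $\delta r\leq e(t)\leq10$ at good points. The disintegration of $\mu$ gives
\[ \int_{\mathcal{G}_p}\theta_X^{-1}d\mu=\int\!\!\int_{\gamma^{-1}(\mathcal{G}_p)}J\,dt\,dq\leq C\mu(B_{10}(p))\int_{\delta r}^{10}e^{-j\lambda}\,de\leq C(1+|\log r|)\max\{1,r^{1-j\lambda}\}. \]
Since $r^{-k}\max\{1,r^{1-j\lambda}\}=r^{-s_k}$, the result follows from (\ref{lower}).
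\end{proof}

Balls that are not thick are close to spaces of lower dimension.

\begin{lem}\label{thick}
Let $\RCD(0,N)$ spaces $(X_i,x_i)$ of dimension $k\geq2$ converge in the pointed measured sense to $(X,x)$. If $\dim X=k$, there is $v>0$ such that $B_1(x_i)$ is $v$-thick for large $i$.
\end{lem}

\begin{proof}
Normalize so that $\mu_i(B_1(x_i))=1$. All constants below are independent of $i$. Take a $k$-regular point $z\in B_{1/2}(x)$ and points $z_i\to z$. For a small fixed $\rho$ and large $i$, Theorem \ref{split} gives a $C$-Lipschitz harmonic map $\Phi:B_{4\rho}(z_i)\to\R^k$ and a set $A_i\subset B_\rho(z_i)\cap\mathcal{R}$ with $\mu_i(A_i)\geq c>0$, on which $(\la\nabla\Phi^\alpha,\nabla\Phi^\beta\ra)\geq\frac12\mathrm{Id}$.

Let $\chi\geq 0$ be a $C$-Lipschitz function equal to $1$ on $B_\rho(z_i)$ and supported in $B_{2\rho}(z_i)$. Consider the matrix valued measure $M^{\alpha\beta}=\Phi_*(\chi\la\nabla\Phi^\alpha,\nabla\Phi^\beta\ra\mu_i)$. For $\zeta\in C^\infty(\R^k)$, harmonicity gives
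\[ \sum_\alpha\int\partial_\alpha\zeta\,dM^{\alpha\beta}=-\int(\zeta\circ\Phi)\la\nabla\chi,\nabla\Phi^\beta\ra\,d\mu_i , \]
so $\operatorname{div}M$ has total variation at most $C$. Moreover $M\geq\frac12\nu\,\mathrm{Id}$, where $\nu=\Phi_*(\mu_i|_{A_i})$. Applying Theorem \ref{serre} to mollifications of $M$, we see that $\nu$ has a density whose $L^{k/(k-1)}$ norm is at most $C$. By H\"older's inequality, each compact $E\subset A_i\cap\{\theta_{X_i}>\Lambda\}$ satisfies
\[ \mu_i(E)\leq\nu(\Phi(E))\leq C\mathcal{H}^k(\Phi(E))^{1/k}\leq C\mathcal{H}^k(E)^{1/k}\leq C\Lambda^{-1/k}. \]
For a large fixed $\Lambda$, the set $A_i\cap\{\theta_{X_i}\leq\Lambda\}$ therefore has measure at least $c/2$.
\end{proof}

Let $\cov(E,r)$ be the least number of balls of radius $r$ needed to cover $E$.

\begin{thm}\label{cover}
Let $0\leq k\leq N-b$ and $\sigma>s_k$. There are $\varepsilon,C>0$ such that every $X\in\Q_b(-\varepsilon)$ with $\dim X\leq k$ satisfies
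\[ \cov(B_R(x),r)\leq C(R/r)^\sigma\quad\text{for all }x\in X\text{ and }0<r\leq R\leq1 . \]
\end{thm}

\begin{proof}
For $k\leq1$ this follows from Theorem \ref{structure}. Let $k\geq2$, and assume the statement for $k-1$.

\textit{Step 1: for $X\in\Q_b(0)$ with $\dim X\leq k$, $x_0\in X$, and any $\sigma>s_k$, the function $r^\sigma\cov(B_2(x_0),r)$ is bounded on $(0,1]$.} By induction we may assume $\dim X=k$. Since $\sigma>s_{k-1}$, there is also $\rho\in(0,1/2)$ such that in every member of $\Q_b(0)$ of dimension less than $k$, every ball of radius $2$ is covered by at most $\rho^{-\sigma}$ balls of radius $\rho/2$.

We claim there is $v>0$ such that each ball $B_R(x)$ of $X$ is either $v$-thick or covered by at most $\rho^{-\sigma}$ balls of radius $\rho R$. If not, take a counterexample $B_{R_i}(x_i)$ for $v=1/i$, and pass to a limit $X_\infty$ of $(R_i^{-1}X,x_i)$. Then $\dim X_\infty\leq k$, and equality would contradict Lemma \ref{thick}. So by Lemma \ref{limit} and the choice of $\rho$, the ball of radius $2$ in $X_\infty$ is covered by at most $\rho^{-\sigma}$ balls of radius $\rho/2$. This contradicts the choice of $B_{R_i}(x_i)$ for large $i$, and proves the claim.

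Let $a_l=\cov(B_2(x_0),\rho^l)$ for $l\geq0$, and take an optimal cover. Its balls lie in $B_4(x_0)$. Each one that is not $v$-thick is covered by at most $\rho^{-\sigma}$ balls of radius $\rho^{l+1}$. The $v$-thick ones are covered by the triples of a maximal disjoint subfamily of them. By Proposition \ref{count} and Bishop--Gromov,
\[ a_{l+1}\leq\rho^{-\sigma}a_l+C(1+l)\rho^{-ls_k}. \]
Since $\sum_l(1+l)\rho^{l(\sigma-s_k)}<\infty$, the sequence $\rho^{l\sigma}a_l$ is bounded, as required.

\textit{Step 2: uniformity.} We claim there is $\varepsilon\in(0,1/2)$ such that in every $X\in\Q_b(-\varepsilon)$ with $\dim X\leq k$, each unit ball satisfies $\cov(B_1(x),r)\leq r^{-\sigma}$ for some $r\in[\varepsilon,1/2]$. If not, counterexamples for $\varepsilon\to0$ subconverge to a space $(X_\infty,x_\infty)$ of dimension at most $k$. Lemma \ref{limit}, and Step 1 with an exponent in $(s_k,\sigma)$, give $r\leq1/2$ with $\cov(B_2(x_\infty),r/2)\leq r^{-\sigma}$. This is a contradiction.

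By scaling, each ball of radius $R\leq1$ is covered by at most $(R/R')^\sigma$ balls of some radius $R'\in[\varepsilon R,R/2]$. Starting from $B_R(x)$, apply this repeatedly to every ball of radius greater than $r$. The sum of the $\sigma$-th powers of the radii never increases, and the final radii lie in $[\varepsilon r,r]$. So there are at most $(R/\varepsilon r)^\sigma$ final balls.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}:]
We work in the setting of Remark \ref{general}. The Assouad dimension dominates the Hausdorff dimension, and the new term increases with $s$, so we take $s$ to be the Assouad dimension. Put $b=\max\{0,r-\beta_1(X)\}$. Let $(Y_i,y_i)$ be the cover of $X_i$ with deck group $G_i=H_1(X_i)$. The kernel in Theorem \ref{SW} has rank at least $b$, so there is a homomorphism $\psi_i:G_i\to\R^b$ under which the image of this kernel spans $\R^b$.

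Let $g$ be a generator of the kernel represented by a loop of length at most $\rho_i$. It moves some point by at most $\rho_i$. As $G_i$ is abelian, this point can be taken within distance $D$ of $y_i$, so $d(g^ly_i,y_i)\leq2D+l\rho_i$ for $l\geq 0$. Fix $\rho>0$. By Bishop--Gromov, there is $L$ independent of $i$ such that among any $L$ points of $B_{2D+1}(y_i)$, two are within distance $\rho$. Once $L\rho_i<1$, it follows that $g^l\in G_i(\rho)$ for some $1\leq l\leq L$. Hence $\psi_i(G_i(\rho))$ spans $\R^b$ for large $i$.

Lemma \ref{limit} now gives a submetry $X'\to X$ with $X'\in\Q_b(K)$ and $\dim X'=k$. By Lemma \ref{orbits}, $k+b\leq N$, which is (\ref{old}). Applying Theorem \ref{cover} to rescalings of $X'$, and using that $X$ is compact, we get $s\leq s_k$. If $s>k$, this forces $k\geq2$ and $s\leq j(1+\lambda)$. So by (\ref{lambda}),
\[ \frac{4s(s-j)}{j}\leq4j\lambda(1+\lambda)=N-b-k\leq N-k-r+\beta_1(X). \]
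The last assertion follows because $4s(s-j)/j>s-k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}:]
Put $j=k-1$, $m=n-k-b$, and now let $\lambda=s/j-1$. The hypotheses say that $j\lambda>1$ and $m\geq4j\lambda(1+\lambda)$. In particular $m/2>1+j\lambda$. Following \cite{PW}, consider on $\R^{m+1}\times T^j$ the smooth metric
\[ dt^2+\varphi(t)^2g_{S^m}+\psi(t)^2g_{T^j},\qquad\varphi=t(1+t^2)^{-1/4},\qquad\psi=(1+t^2)^{-\lambda/2}, \]
with $g_{T^j}$ flat. Its Ricci eigenvalues in the radial, toral, and spherical directions are
\begin{gather*}
\frac{(m/4-j\lambda(1+\lambda))t^2+3m/2+j\lambda}{(1+t^2)^2},\qquad\lambda\,\frac{(m/2-1-j\lambda)t^2+m+1}{(1+t^2)^2},\\
-\frac{\varphi''}{\varphi}+(m-1)\frac{1-\varphi'^2}{\varphi^2}-j\frac{\varphi'\psi'}{\varphi\psi}.
\end{gather*}
All three are non-negative, the last because $\varphi''\leq0$, $0<\varphi'\leq1$, and $\psi'\leq0$. Rescaling the metric and the torus, we see that $Ric\geq0$ also for the warping functions
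\[ \varphi_\varepsilon=\sqrt\varepsilon\,t(\varepsilon^2+t^2)^{-1/4},\qquad\psi_\varepsilon=(\varepsilon^2+t^2)^{-\lambda/2}. \]

Choose a smooth function $\varrho$ on $[0,4]$ with $\varrho(4-t)=\varrho(t)$, which equals $t$ on $[0,1]$ and is non-decreasing on $[0,2]$. The warping functions $\varphi_\varepsilon\circ\varrho$ and $\psi_\varepsilon\circ\varrho$ define a smooth metric on $M_\varepsilon=S^{m+1}\times T^j$. For $t\in[1,3]$, their logarithms have uniformly bounded first and second derivatives, and $|(\varphi_\varepsilon\circ\varrho)'|\leq1$ for small $\varepsilon$. So the spaces $M_\varepsilon$ have a uniform lower Ricci curvature bound. Their diameters are uniformly bounded, since every point is within distance $2$ of $\{t=2\}$.

As $\varepsilon\to0$, the spheres $S^m$ shrink to points. For $\delta<1$, the region $\{\delta\leq t\leq4-\delta\}$ is $\delta$-dense, and it is convex because both warping functions become uniformly negligible or monotone there in the following sense: the sphere factor contributes $O(\sqrt\varepsilon)$ to distances, and on the quotient by it, clamping $t$ to $[\delta,4-\delta]$ is 1-Lipschitz since $\psi_\varepsilon$ is decreasing. Hence $M_\varepsilon$ converges to the completion $X$ of
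\[ \big((0,4)\times T^j,\ dt^2+\varrho(t)^{-2\lambda}g_{T^j}\big). \]
The distance between nearby boundary points $x,x'\in T^j$ is comparable to
\[ \inf_{t>0}\big(t+t^{-\lambda}|x-x'|\big)\asymp|x-x'|^{1/(1+\lambda)}. \]
So $X$ is homeomorphic to $[0,4]\times T^j$, and its boundary has Hausdorff dimension $j(1+\lambda)=s$. Its interior is a smooth $k$-manifold. Thus $X$ has rectifiable dimension $k$, Hausdorff dimension $s$, and $\beta_1(X)=j$. Finally, let $X_i$ be the product of $M_{1/i}$ with a flat $b$-dimensional torus of diameter at most $1/i$. Then $X_i$ has dimension $n$, $\beta_1(X_i)=j+b$, and $X_i\to X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nine}:]
Every $\RCD(K,N)$ space belongs to $\Q_0(K)$, so the bound follows from Theorem \ref{cover} with $b=0$, after rescaling. If the Hausdorff dimension $s$ exceeds $k$, then as above,
\[ N\geq k+\frac{4s(s-j)}{j}>k+\frac{4k}{j}=j+5+\frac4j\geq9 . \]
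For $n\geq10$, apply Theorem \ref{sharp} with $k=3$, $b=0$, and $s=3.1$.
\end{proof}

\end{document}
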